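\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}

\title{Structurally stable foliations, expanding directions and Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a minimal cooriented codimension one foliation of a closed oriented 3-manifold is $C^1$-structurally stable if and only if it is homeomorphic to the weak stable foliation of an Anosov flow, with holonomy uniformly expanding along the orbits. As a corollary, a $C^1$-structurally stable minimal action of a closed surface group on the circle is conjugate to a finite lift of a Fuchsian action.
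\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in dynamics is that only hyperbolic systems keep their topological type under all small perturbations. For diffeomorphisms and flows in the $C^1$ topology this is the stability conjecture of Palis and Smale, proved by Ma\~n\'e \cite{Man88} and Hayashi \cite{Hay97}. The problem of deciding which foliations are structurally stable dates from the 1970s \cite{LS73,RR75}. In this paper we solve it, in class $C^1$, for minimal codimension one foliations of 3-manifolds.

A foliation is \textbf{minimal} if all of its leaves are dense. We give the space of $C^1$ foliations Epstein's topology \cite{Eps77}, in which two foliations are close when they are defined on the same finite cover by $C^1$-close submersions. A foliation $\FF$ is \textbf{structurally stable} if, for every $\epsilon>0$, each foliation close enough to $\FF$ is carried to $\FF$ by a homeomorphism $\epsilon$-close to the identity.

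The stable minimal foliations found so far come from Anosov flows. Ghys--Sergiescu \cite{GS80} proved a strong form of stability for the weak foliations of suspension flows, and Sullivan's theorem \cite{Sul85} that expanding hyperbolic actions are stable applies to those of geodesic flows. Other work concerns proper foliations \cite{Bru94} and compact leaves \cite{Tsu94}. The closest converse that we know of is in class $C^0$ and is restricted to foliated circle bundles: Mann--Wolff \cite{MW24} showed that a rigid action of a closed surface group by circle homeomorphisms is semiconjugate to a finite lift of a Fuchsian action. They deform an action by bending along a vertical torus. A general foliation has no such tori, and a small perturbation supported in a chart is only an isotopy.

We call $\FF$ an \textbf{Anosov foliation} if there is a flow $\psi$, topologically conjugate to a smooth Anosov flow, such that $\FF$ is the weak stable foliation of $\psi$, and the holonomy of $\FF$ along every sufficiently long orbit segment of $\psi$ has derivative at least $2$. The last condition is automatic when the conjugacy is a $C^1$ diffeomorphism.

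\begin{thm}\label{thm:main}
Let $\FF$ be a minimal cooriented codimension one $C^1$ foliation of a closed oriented 3-manifold $M$. Then $\FF$ is structurally stable if and only if it is an Anosov foliation.
\end{thm}

The ``if'' direction is a shadowing argument of a familiar kind, and the content of the theorem is the converse. We do not treat non-minimal foliations, or the $C^r$ topologies with $r\geq2$.

\begin{cor}\label{cor:existence}
A closed oriented 3-manifold has a structurally stable minimal cooriented codimension one foliation if and only if it has a transitive Anosov flow with orientable invariant foliations.
\end{cor}

\begin{proof}
The weak stable foliation of a smooth Anosov flow in dimension three is $C^1$ \cite{HPS77}, and it is minimal exactly when the flow is transitive. Apply Theorem \ref{thm:main}.
\end{proof}

We also obtain a $C^1$ counterpart of the theorem of Mann--Wolff.

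\begin{cor}\label{cor:circle}
Let $\Sigma$ be a closed oriented hyperbolic surface and let $\rho:\pi_1(\Sigma)\to\mathrm{Diff}^1_+(S^1)$ be a minimal action. Suppose that, for every $\epsilon>0$, all actions close enough to $\rho$ are conjugate to $\rho$ by homeomorphisms $\epsilon$-close to the identity. Then $\rho$ is topologically conjugate to the lift of a Fuchsian action to a finite cover of the circle.
\end{cor}

\begin{proof}
Foliations near the suspension of $\rho$ are transverse to the circle fibers and have holonomy near $\rho$. So the suspension is structurally stable, hence Anosov. By Ghys \cite{Ghy84}, an Anosov flow on a circle bundle is orbit equivalent to a finite cover of a geodesic flow. The equivalence conjugates the actions of the fundamental groups on the leaf spaces of the universal covers. Dividing by the centers gives the conjugacy.
\end{proof}

We perturb $\FF$ by cutting it along a thin transverse wall and regluing with a shear. The wall is non-compact and its ends branch infinitely often, so that the shear dies out in the $C^1$ topology. Repeated subdivision of this kind is a feature of Tsuboi's work in class $C^1$ \cite{Tsu89}. Shearing gives a substitute for Franks' lemma \cite{Fra71}, and it shows that each leaf of a stable foliation has at most one point at infinity toward which the holonomy expands. To find such a point we must exclude non-expandable points in the sense of \cite{DKN09}. We do this without a closing lemma, by playing Denjoy's construction against H\"older's theorem on free actions. The geodesics toward the expanding points then form the flow. This last way of producing an Anosov flow appears in work of Calegari \cite{Cal06}.

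Section \ref{sec:prelim} sets up perturbations of holonomy and deals with foliations that have an invariant transverse measure. We construct the walls in Section \ref{sec:walls}. Uniqueness of the expanding direction is proved in Section \ref{sec:directions}, and non-expandable points are excluded in Section \ref{sec:nonexpandable}. In Section \ref{sec:flow} we build the flow, and in Section \ref{sec:converse} we check that Anosov foliations are stable.

\section{Preliminaries}\label{sec:prelim}

\begin{conv}
We fix $M$ and $\FF$ as in Theorem \ref{thm:main}, with $M$ connected, and a smooth flow transverse to $\FF$. Its orbit segments are called \textbf{vertical} and are parametrized by time. Paths are leafwise unless we say otherwise.
\end{conv}

\subsection{Holonomy}

A path $c$ can be pushed vertically into nearby leaves, and we call the results its \textbf{parallel copies}. They define the holonomy along $c$, a $C^1$ map between vertical segments. Let $D(c)$ be its derivative at the initial point of $c$. This number is multiplicative, continuous in $c$, and invariant under leafwise homotopy rel endpoints. For any continuous leafwise metric, compactness of $M$ gives a constant $\Lambda$ with
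\begin{equation}\label{eq:lip}
|\log D(c)|\leq\Lambda(1+\mathrm{length}(c)).
\end{equation}
It also gives a function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, satisfying the following \textbf{distortion estimate}. Suppose that a vertical segment keeps length at most $\delta$ as it is transported along a path of length at most $n$, where $n\geq1$. Then the logarithm of the derivative of the holonomy varies by at most $n\omega(\delta)$ on the segment.

By minimality, an open vertical segment meets every leaf in a net, that is, in a set within bounded distance of all points of the leaf. Since $\FF$ has no compact leaf, Novikov's theorem applies \cite{Nov65,Sol84}. The leaves of the lifted foliation $\wt\FF$ of $\wt M$ are planes, and each meets any lifted vertical segment at most once. For $x,y$ in a leaf of $\wt\FF$ we write $D(x,y)$ for the derivative along a path from $x$ to $y$.

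\subsection{Cocycles}

A \textbf{box} is a chart with horizontal plaques and vertical flow lines. Cover $M$ by finitely many small boxes $U_i$, so that all the boxes meeting any one of them lie well inside a common \textbf{large box}. Choose disjoint vertical segments $\tau_i$ crossing the $U_i$, put $\tau=\bigcup\tau_i$, and let $f_i:U_i\to\tau_i$ be the projection along plaques. The transition maps, defined by $f_i=g_{ij}f_j$, form the holonomy cocycle $g$.

By a \textbf{cocycle near $g$} we mean a family $\hat g$ of $C^1$ maps $\hat g_{ij}$, close to the $g_{ij}$, with $\hat g_{ij}\hat g_{jk}=\hat g_{ik}$. As usual, such relations are only required on a fixed slightly smaller cover, and we suppress these shrinkings from the notation. The following fact is standard; see \cite{BH90}.

\begin{lem}\label{lem:realize}
A cocycle $\hat g$ that is $C^1$-close to $g$ is the holonomy cocycle of a foliation close to $\FF$.
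\end{lem}

\begin{proof}
We construct submersions $\hat f_i$ near $f_i$, with $\hat f_i=\hat g_{ij}\hat f_j$, by induction on $i$. The functions $\hat g_{ij}\hat f_j$ with $j<i$ agree on overlaps, and they are $C^1$-close to $f_i$. Interpolate between them and $f_i$ with a fixed cutoff function, and shrink the cover slightly.
\end{proof}

A homeomorphism near the identity that carries this foliation to $\FF$ induces increasing maps $h_i$ near the identity with $h_i\hat g_{ij}=g_{ij}h_j$. We call $h=(h_i)$ a \textbf{conjugacy} from $\hat g$ to $g$. It intertwines the holonomies of $\hat g$ and $g$ along every chain of boxes.

\subsection{Denjoy blow-ups}

If a leaf $L$ has no holonomy, then $D(x,y)$ is well defined for $x,y\in L$.

\begin{lem}\label{lem:denjoy}
Let $L$ be a leaf without holonomy and let $x\in L$. Put
\[
S_n=\sum\{D(x,y):y\in L\cap\tau,\ n\leq d_L(x,y)<n+1\}.
\]
If $S_n\leq e^{o(n)}$, then $\FF$ is a limit of non-minimal foliations, and so it is not structurally stable.
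\end{lem}

\begin{proof}
Fix $\epsilon>0$. Choose a function $\rho$ with $0\leq\rho'\leq\epsilon$ and $\rho'(t)\to0$ as $t\to\infty$, such that $\sum_yD(x,y)e^{-\rho_y}<\infty$, where $\rho_y=\rho(d_L(x,y))$. For a small $s>0$, replace each $y\in L\cap\tau$ by an interval $I_y$ of length $sD(x,y)e^{-\rho_y}$. Following Yoccoz (see \cite{DKN07}), parametrize the interior of $I_y$ by the map $\theta_y:\R\to I_y$ with
\[
\theta_y'(t)=\frac{s}{\pi}\,\frac{D(x,y)}{t^2+e^{2\rho_y}}.
\]
When $g_{ij}(y)=y'$, define $\hat g_{ij}=\theta_{y'}\theta_y^{-1}$ on $I_y$. Elsewhere let $\hat g_{ij}$ be induced by $g_{ij}$. This is a cocycle. Its derivative on $I_y$ is
\[
g_{ij}'(y)\,\frac{t^2+e^{2\rho_y}}{t^2+e^{2\rho_{y'}}}.
\]
The second factor tends to $1$ at the ends of $I_y$, and it lies between $e^{\pm2|\rho_y-\rho_{y'}|}$. Now $|\rho_y-\rho_{y'}|$ is $O(\epsilon)$, and it tends to $0$ as $y$ leaves compact subsets of $L$. Hence this derivative, extended by $g'_{ij}$ off the inserted intervals, is a continuous function, and $\hat g_{ij}$ is its primitive. So $\hat g$ is $C^1$, and it is $O(\epsilon)$-close to $g$ when $s$ is small. The interiors of the $I_y$ form a proper invariant open set. Apply Lemma \ref{lem:realize}.
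\end{proof}

\begin{cor}\label{cor:measure}
If $\FF$ has an invariant transverse measure, then it is not structurally stable.
\end{cor}

\begin{proof}
By minimality the measure has full support and no atoms. In the coordinates that it defines, the $g_{ij}$ are translations. So the leaves have no holonomy, and the number of terms in $S_n$ grows polynomially. Given $\delta>0$, a vertical segment about $x$ of small enough measure has length at most $\delta$ under every holonomy. The distortion estimate then bounds each term of $S_n$ by a constant times $e^{(n+1)\omega(\delta)}$. Thus $S_n\leq e^{o(n)}$.
\end{proof}

\subsection{Stable foliations}

\begin{conv}
From here to the end of Section \ref{sec:flow}, $\FF$ is structurally stable.
\end{conv}

By Corollary \ref{cor:measure}, $\FF$ has no invariant transverse measure. This has two consequences. First, by Candel's theorem \cite{Can93}, applied after leafwise smoothing \cite{Cal01}, the leaves carry continuously varying hyperbolic metrics. We use these metrics from now on. Their injectivity radius is bounded below, and each leaf $\lambda$ of $\wt\FF$ has a circle at infinity $\partial_\infty\lambda$. We let $R_0$ bound the diameter of the plaques of large boxes.

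Second, some leafwise loop has $D\neq1$. This is the $C^1$ version of Sacksteder's theorem, due to Hurder; see \cite{DKN07}. The fundamental group of a leaf is generated by simple loops, so we can fix a simple closed curve $\gamma$ in a leaf, disjoint from $\tau$, with $D(\gamma)<1$.

\begin{lem}\label{lem:conjugacy}
There is a $C^1$-neighborhood $\UU$ of $g$ such that every $\hat g\in\UU$ has a conjugacy $h$ to $g$, and $h\to\id$ uniformly whenever $\hat g\to g$ uniformly within $\UU$.
\end{lem}

\begin{proof}
Every nondegenerate vertical segment meets the leaf of $\gamma$. We can transport it to $\gamma$ and then backward around $\gamma$. So there is a small $\epsilon_0>0$ such that every such segment reaches length $2\epsilon_0$ along some path. Choose $\UU$ so that the conjugacies can be taken $\epsilon_0$-close to the identity.

Suppose that $\hat g^n\to g$ uniformly, while $t_n\to t$ and $h^n(t_n)\to t'\neq t$. Along any fixed chain of boxes, the images of $t$ and $t'$ under $g$ are limits of pairs of the form $y_n,h^n(y_n)$. So they remain within $\epsilon_0$ of each other, a contradiction.
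\end{proof}

\section{Walls and shears}\label{sec:walls}

In this section we show how to change the holonomy of $\FF$ at chosen places. The main result is Proposition \ref{prop:shear}. We begin by building a region of $M$ into which the ends of a wall can disappear.

\subsection*{Spirals}

Let $I$ be a short closed vertical segment centered at a point $o\in\gamma$. The holonomy along $\gamma$ is a contraction $a:I\to I$. The parallel copies of $\gamma$ starting on $I$ form a strip $S_a$, which is embedded except that both of its ends lie on $I$. Starting at $e\in I\setminus a(I)$ and following these copies forever, we trace a properly embedded ray in the leaf of $e$, called the \textbf{spiral} of $e$.

The spirals in a leaf are disjoint and form a locally finite family. Such a family of rays does not separate a surface, because a path can be rerouted around the initial point of each ray that it meets. Some complementary component of $\gamma$ in its leaf is unbounded, so it contains an interior point of $I\setminus a(I)$. We can therefore join $o$ to such a point by an embedded arc that is otherwise disjoint from $S_a$ and $\tau$. Its parallel copies starting on a short segment $I'$ about $o$ form a strip $S_b$. This strip meets $S_a$ only at its ends, and its holonomy $b$ maps $I'$ into the interior of $I\setminus a(I)$.

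Put $K=S_a\cup S_b$, which we may assume disjoint from $\tau$. The oriented paths making up the two strips are called \textbf{tracks}. Fix an open interval $E$ with closure in the interior of $I\setminus(a(I)\cup b(I'))$. Each point of $I$ is the terminal point of at most one track, and no track terminates in $E$. So \emph{every point of $K$ has a unique past}, obtained by following tracks backward, and this past stops if it reaches $E$.

From now on all spirals start in $E$. An \textbf{admissible line} is an embedded line in a leaf consisting of two spirals and an arc joining their initial points. We take the arc disjoint from $\tau$ and such that the vertical strip over it is smooth. This can be arranged by a small isotopy.

\begin{lem}\label{lem:lines}
Let $L$ be a leaf.
\begin{itemize}
\item[(1)] Let $S\subset L$ be a compact subsurface whose complementary components are unbounded. Every properly embedded arc in $S$ is the intersection of $S$ with an admissible line.
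\item[(2)] Let $\ell\subset L$ be an embedded geodesic line that meets each of two disjoint embedded half-planes in a ray. Then $\ell$ can be made admissible by changing it only in these half-planes.
\end{itemize}
\end{lem}

\begin{proof}
(1) Each complementary component contains infinitely many points of $E$, and all but finitely many spirals miss $S$. Choose two distinct spirals missing $S$, in the components adjacent to the ends of the arc. Join the first end to the first spiral in the complement of $S$ and the spirals. This produces a ray starting on a boundary circle, which does not separate its component. So the second end can be joined to the second spiral disjointly.

(2) It suffices to find a spiral in each half-plane. Lifts of $\gamma$ are quasi-geodesics, and spirals converge uniformly to $\gamma$. By the local-to-global principle, lifted spirals are uniform quasi-geodesics. Take lifted spirals whose initial points converge to an interior point of the ideal boundary of a lifted half-plane. By local finiteness they leave every compact set, so their visual diameters tend to zero. They eventually lie in the half-plane.
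\end{proof}

Part (2) is a special case of the density of markers in Thurston's leaf pocket theorem \cite{CD03}.

\subsection*{Shears}

For a compactly supported $C^1$ diffeomorphism $\varphi$ of an open interval, put
\[
\delta(\varphi)=\sup|\varphi-\id|,\qquad\kappa(\varphi)=\sup|\log\varphi'|.
\]
Let $\ell_1,\dots,\ell_N$ be disjoint cooriented admissible lines in a leaf $L$. Let $\alpha_j$ be the arc of $\ell_j$, and mark an interior point $p_j\in\alpha_j$. We call the lines \textbf{separated} if any two distinct lifts of them to the universal cover of $L$ are more than $R_0$ apart.

\begin{prop}\label{prop:shear}
For every compact set $C\subset L$ there are open vertical segments $J_j$ about the $p_j$ with the following property. Let $\varphi_j$ be compactly supported $C^1$ diffeomorphisms of the $J_j$. Suppose that $\kappa=\max\kappa(\varphi_j)\leq1/2$ and that $\delta=\max\delta(\varphi_j)$ is small enough. Then there is a cocycle $\hat g$ such that:
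\begin{itemize}
\item[(1)] If a path in $C$ with ends on $\tau$ crosses the lines only at marked points, then its $\hat g$-holonomy is obtained from its $g$-holonomy by inserting $\varphi_j^{\pm1}$ at each crossing. This holds on a neighborhood of the initial point that does not depend on the $\varphi_j$.
\item[(2)] $\|\hat g-g\|_{C^0}\leq C_1\delta$, where $C_1$ depends on the lines but not on $C$.
\item[(3)] $\|\hat g-g\|_{C^1}\leq C_2\kappa+o(1)$ as $\delta\to0$. If the lines are separated, then $C_2$ can be taken to be a constant $C_0$ that does not depend on $L$, the lines or $C$.
\end{itemize}
\end{prop}

\begin{proof}
Enlarge $C$ so that it contains every large plaque meeting an arc $\alpha_j$.

\emph{The wall.} Let $k$ be large, so that $a^k(I)$ lies in the interior of $I'$. A \emph{block} consists of $k$ or $k+1$ passages through $S_a$ followed by one passage through $S_b$. For $e\in E$, let $T_k(e)$ be the union of all concatenations of blocks starting at $e$. By uniqueness of the past, these sets are disjoint embedded binary trees, and they form a product family over $E$. The first edge of $T_k(e)$ consists of the first $k$ turns of the spiral of $e$. The other edges have holonomy $a^kb$ or $a^kba$, and both maps are contractions.

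It follows that the edges of generation $n$ accumulate as $n\to\infty$, uniformly in $e$, only on the compact set $Z_k$ of points whose past is infinite and made of blocks. (The most recent block may be incomplete.) The set $C$ meets finitely many tracks. A given track meets $Z_k$ for at most two values of $k$, and a point of $T_k(e)$ beyond the first edge has a finite past of at least $k$ tracks. So we can fix $k$ so large that $C$ misses $Z_k$ and meets the trees $T_k(e)$ only in their first edges.

Let $W_j$ be the union of $\alpha_j$ with the trees $T_k(e)$ at its two endpoints. If the $J_j$ are short, the parallel copies of the $W_j$ through the $J_j$ form disjoint embedded products $W_j\times J_j$. Indeed, the trees are disjoint from each other by uniqueness of the past. Their late generations stay near $Z_k$, hence away from the arcs, and the remaining part is a thin thickening of a compact embedded graph in $L$. For the same reason, the wall $\bigcup W_j\times J_j$ meets a neighborhood of $C$ only in the thickened lines.

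\emph{The jumps.} To each edge of $W_j$ we attach a diffeomorphism of the vertical segment over it, called its \emph{jump}, which is transported along the edge by holonomy. The arc $\alpha_j$ and the two first edges receive $\varphi_j$. If an edge arrives at a branch point with jump $\varphi$, write
\[
\varphi=\varphi_{(2)}\varphi_{(1)},\qquad\varphi_{(1)}=\tfrac12(\id+\varphi),
\]
in the coordinate of $I$. A transverse path pushed past the branch point crosses the two outgoing edges in turn. Give $\varphi_{(1)}$ to the first of them and $\varphi_{(2)}$ to the second.

Both factors have displacement $\delta(\varphi)/2$. Their derivatives at corresponding points are $(1+\varphi')/2$ and $2/(1+1/\varphi')$. Hence $\kappa(\varphi_{(i)})\leq\frac23\kappa(\varphi)$ as long as $\kappa(\varphi)\leq1$. Since the edges contract, the jumps of generation $n$ have displacement at most $A2^{-n}\delta$ all along their edges, where $A$ depends on the arcs but not on $k$.

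Conjugating $\varphi$ by a map $w$ changes $\log\varphi'(t)$ by $\log w'(\varphi(t))-\log w'(t)$. Let $\omega_k$ be a common modulus of continuity for $\log w'$, as $w$ ranges over the holonomies along subpaths of edges. The maximum $\kappa_n$ of $\kappa(\cdot)$ over the jumps of generation $n$ then satisfies
\[
\kappa_0\leq\kappa+o(1),\qquad\kappa_{n+1}\leq\tfrac23\kappa_n+\omega_k(A2^{-n}\delta).
\]
Therefore $\sup_n\kappa_n\leq\kappa+o(1)$ as $\delta\to0$, and $\kappa_n\to0$ as $n\to\infty$.

The jumps lying on $S_a$ have disjoint supports and tend to the identity in the $C^1$ topology. So together they form one $C^1$ diffeomorphism of $I$, which is the identity near the endpoints. The same holds for $S_b$ and $I'$. We thus have $C^1$ jumps on finitely many vertical strips, namely $S_a$, $S_b$ and the $\alpha_j\times J_j$.

\emph{The cocycle.} Define a new holonomy by following leaves and applying the jump, or its inverse, whenever a strip is crossed. It is trivial around every small loop. Along $I$ this holds by the choice of the factors, and where two strips cross each other their jumps have disjoint supports. So inside a large box the new holonomy depends only on the endpoints of the base path. Let $\hat g_{ij}$ be the new holonomy from $\tau_j$ to $\tau_i$. This is a $C^1$ cocycle, and (1) holds because near $C$ the wall consists of the thickened lines.

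Represent the $g_{ij}$ by finitely many families of parallel paths transverse to the strips. They cross $K$ a bounded number of times, and they cross the $\alpha_j\times J_j$ a number of times bounded in terms of the arcs. This gives (2) and the first part of (3).

Finally, suppose that the lines are separated. A large plaque that meets some $\alpha_j\times J_j$ is close to a plaque in $C$, so it meets the wall only in thickened lines. A lift of it meets just one lifted line, and that line separates its leaf. So the jumps along any path in this plaque compose either to the identity or to a holonomy conjugate of one $\varphi_j^{\pm1}$. The conjugating maps form a finite family, so the result has $\kappa(\cdot)\leq\kappa+o(1)$. In all other plaques only $K$ is crossed, and the number of crossings depends only on $K$ and the cover. This gives $C_0$.
\end{proof}

\section{Expanding directions}\label{sec:directions}

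We now apply shears to our stable foliation, first along closed geodesics and then along bi-infinite ones. For a loop $c$ based on $\tau$, we write $g_c$ and $\hat g_c$ for its holonomies and use $0$ as the coordinate of its base point.

\begin{prop}\label{prop:loops}
Every leaf is a plane or an annulus. There is $\eta>0$ such that every closed leafwise geodesic $c$ satisfies $|\log D(c)|\geq\eta\,\mathrm{length}(c)$.
\end{prop}

\begin{proof}
Suppose first that a loop $c$ crosses an admissible line exactly once. We claim that $0$ is an isolated fixed point of $g_c$. By Sard's theorem, there are arbitrarily small constants $s$ for which $g_c+s$ has finitely many fixed points in a fixed compact neighborhood of $0$. By Proposition \ref{prop:shear}, we can realize $g_c+s$ on such a neighborhood as $\hat g_c$, with $\hat g\to g$ as $s\to0$. The conjugacy of Lemma \ref{lem:conjugacy} then shows that $g_c$ has finitely many fixed points near $0$.

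Suppose that a leaf $L$ has non-cyclic fundamental group. Take a compact connected subsurface $S\subset L$ with first Betti number at least two and unbounded complementary components. View $S$ as a disk with bands attached. Let $c_1,c_2$ be loops with a common base point that run over two different bands. By Lemma \ref{lem:lines}(1), there are admissible lines $\ell_1,\ell_2$ such that $\ell_i$ crosses $c_i$ once and misses the other loop. In particular $0$ is an isolated fixed point of $g_{c_2}$.

Apply a small shear along $\ell_1$ that moves the marked point. Then $\hat g_{c_2}=g_{c_2}$ near $0$, so $h(0)$ is a fixed point of $g_{c_2}$ close to $0$. Hence $h(0)=0$. But $g_{c_1}$ fixes $0$ and $\hat g_{c_1}$ does not, a contradiction. So every leaf has cyclic fundamental group. Leaves are orientable and have no cusps, so each is a plane or an annulus with a closed geodesic core.

Let $c$ be the core of an annulus, and put $N=\lfloor\mathrm{length}(c)/(R_0+2)\rfloor$. Take $N$ evenly spaced geodesic lines orthogonal to $c$. Make them admissible using Lemma \ref{lem:lines}(2), in half-planes so far out that each line projects to $c$ within distance less than $1$ of its foot. Projection to the axis is $1$-Lipschitz, so the lines are separated. Mark them at their intersections with $c$.

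Fix $\theta\in(0,1/2)$ such that $\UU$ contains the $2C_0\theta$-ball about $g$. This constant does not depend on $c$. Take $\varphi_j$ fixing $p_j$, with $\kappa(\varphi_j)=\theta$, with derivative $e^{\pm\theta}$ at $p_j$, and with very small support. Then $\hat g\in\UU$, and we can arrange either sign in
\[
\hat g_c(0)=0,\qquad\hat g_c'(0)=e^{\pm N\theta}D(c).
\]
As the supports shrink, $h$ tends to the identity by Lemma \ref{lem:conjugacy}. Since $0$ is an isolated fixed point of $g_c$, we get $h(0)=0$. If $|\log D(c)|<N\theta$, the two signs show that $0$ is both attracting and repelling for $g_c$, which is absurd. Thus $|\log D(c)|\geq N\theta$.

The same argument with a single line and an arbitrarily small $\theta$ shows that $\log D(c)\neq0$ for every core. The closed geodesics of length at most $R_0+2$ form a compact set, on which $|\log D|$ is therefore bounded below. The two bounds give $\eta$.
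\end{proof}

Let $\lambda$ be a leaf of $\wt\FF$. A point $\xi\in\partial_\infty\lambda$ is an \textbf{expanding direction} if a geodesic ray $r$ toward $\xi$ satisfies $D(r(0),r(t))\geq c_0e^{\chi t}$ for some $c_0,\chi>0$ and all $t\geq0$. By \eqref{eq:lip}, this does not depend on the ray.

\begin{prop}\label{prop:unique}
Every leaf of $\wt\FF$ has at most one expanding direction.
\end{prop}

\begin{proof}
Suppose that $\lambda$ has two, and let $L$ be the leaf that it covers. We first find a geodesic $c$ in $L$ with both ends expanding, and an admissible line $\ell$ that crosses it exactly once.

If $L$ is a plane, join the two directions by $c$ and take $\ell$ orthogonal to $c$. If $L$ is an annulus, let $A$ generate its deck group. At most one end of the axis of $A$ is expanding, so there is an expanding direction $\xi$ not fixed by $A$. Let $c$ be the projection of the geodesic from $\xi$ to $A\xi$. Let $\ell$ be the projection of the full line orthogonal to this geodesic and to the axis. In both cases $\ell$ crosses $c$ exactly once, and Lemma \ref{lem:lines}(2) makes it admissible without creating more crossings. Mark the crossing point $p$.

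Follow $c$ by a chain of plaques, meeting $\tau$ at points $x_n$, $n\in\Z$. Let $g_n$ be the transition map taking $x_n$ to $x_{n+1}$, and let $P_n$ be the derivative of the holonomy from $p$ to $x_n$ along the chain. We can choose the chain so that $P_n\geq c_0e^{\chi|n|}$ for some $c_0,\chi>0$.

Fix a large $T$. Apply Proposition \ref{prop:shear} to a compact set containing the path from $x_{-T}$ to $x_T$ through $p$. Take $\varphi=\id+sv$, where $v$ is a bump function on $J$ with $v(p)=\max|v|=1$, and let $s\to0$. Put
\[
y_n=h^{-1}(x_n),\qquad d_n=|y_n-x_n|/P_n.
\]
Then $\hat g_n(y_n)=y_{n+1}$, and $\sup_n|y_n-x_n|\to0$ as $s\to0$. So for small $s$ the derivative of $g_n$ between $x_n$ and $y_n$ is within a factor $e^{\chi/2}$ of $P_{n+1}/P_n$. By Proposition \ref{prop:shear}(2),
\[
d_n\leq e^{\chi/2}\Bigl(d_{n+1}+\frac{C_1s}{P_{n+1}}\Bigr),\qquad
d_n\leq e^{\chi/2}d_{n-1}+\frac{C_1s}{P_n}.
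\]
We also have $d_n=O(e^{-\chi|n|})$. Iterating the first inequality forward from $T$ and the second backward from $-T$ gives $d_{\pm T}\leq C_3se^{-\chi T}$, where $C_3$ does not depend on $T$.

Transport $y_{\pm T}$ to $J$ by the holonomy of $\FF$, and call the results $t_\pm$. For small $s$ they are within $2C_3se^{-\chi T}$ of $p$. Proposition \ref{prop:shear}(1) gives $\varphi(t_-)=t_+$, so
\[
s(1+o(1))=sv(t_-)=t_+-t_-\leq4C_3se^{-\chi T}.
\]
This is false if $T$ was chosen large enough.
\end{proof}

\section{Non-expandable points}\label{sec:nonexpandable}

The goal of this section is the following statement, which will supply the expanding directions.

\begin{prop}\label{prop:expand}
Every point of $M$ is the initial point of a path $c$ with $D(c)>2$.
\end{prop}

At a point where this fails, Lemma \ref{lem:denjoy} forces many holonomy maps to nearly coincide. We will get a contradiction from a local form of H\"older's theorem, proved by the classical Archimedean argument.

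Let $u,v$ be increasing continuous maps from an interval $I_0$ to $\R$. A reduced word in $u^{\pm1},v^{\pm1}$ is \textbf{defined at} $t\in I_0$ if the successive images of $t$ under its letters exist and lie in $I_0$. The points at which a word is defined form an interval.

\begin{lem}\label{lem:holder}
Suppose that all words of length at most $30$ are defined at some $x\in I_0$. Then some nontrivial reduced word fixes a point at which it is defined.
\end{lem}

\begin{proof}
Suppose not. Then distinct reduced words never agree at a point where both are defined. So an inequality between two words at one point holds on any interval containing that point on which both are defined.

After inverting and exchanging the generators, we may assume $x<v(x)<u(x)$. Put $x_j=u^j(x)$ and $Z=[x_{-10},x_{10}]$. All four letters are defined on $[x_{-29},x_{29}]$. Call a word \emph{tame} if the successive images of some $t\in[x_{-1},x_1]$ stay in $Z$. A tame word is defined on all of $Z$. Indeed, by induction each initial subword is defined on $Z$. It lies between $u^{-11}$ and $u^{11}$ at $t$, hence on $Z$, so the next letter can be applied. In particular, the tame words are totally ordered by their values on $Z$. Let $w$ be whichever of $(uv)^{-1}vu$ and its inverse is larger than the identity.

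Define $t_0=x$, and let $t_{i+1}=v(t_i)$ if $t_i\leq x$ and $t_{i+1}=u^{-1}(t_i)$ otherwise. This sequence stays in $[x_{-1},x_1]$, and the word leading from one term to a later one is reduced and nontrivial. Taking two close terms, and inverting the word if necessary, we find a tame word $z$ and a point $t\in[x_{-1},x_1]$ with $z(t)-t$ positive and as small as we like. Every initial subword of $z$ lies between $u^{-2}$ and $u^2$ on $Z$.

Choose one such word $z_0$ with $z_0<v$ and $z_0<w$. By uniform continuity, we can then choose $z$ and $t$ with $z<z_0$ and $z_0(z(t))<w(t)$. Thus
\[
\id<z<v<u,\qquad z^2(t)<w(t).
\]
The points $z^j(t)$ increase until they leave $Z$, and $z^{j+1}$ is tame as long as $z^j(t)\leq x_7$. So there are $m,n$ with $z^m\leq u<z^{m+1}$ and $z^n\leq v<z^{n+1}$ at $t$, and hence on $Z$. It follows that
\[
vu(t)<z^{m+n+2}(t)\leq uv(z^2(t)),\qquad uv(t)<z^{m+n+2}(t)\leq vu(z^2(t)),
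\]
where all the points involved lie in $Z$. Hence $w(t)<z^2(t)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expand}]
Suppose that there is a point $x$ in a leaf $\lambda$ of $\wt\FF$ with $D(x,y)\leq2$ for all $y\in\lambda$. By Proposition \ref{prop:loops}, $\lambda$ covers a plane. By Lemma \ref{lem:denjoy}, there is $\nu>0$ such that $S_n\geq e^{\nu n}$ for infinitely many $n$. We work with a large such $n$.

\emph{Step 1: many maps that nearly coincide.} By \eqref{eq:lip}, the terms of $S_n$ fall into $O(n)$ dyadic ranges. So for some $i$ and some $\Delta\leq2$, at least $e^{\nu n}/(\Delta\cdot O(n))$ of the points $y$ in that sum project to $\tau_i$ and have $D(x,y)\in[\Delta,2\Delta]$. Cut $\tau_i$ into intervals of length $\Delta e^{-\nu n/2}$. We obtain a set $Y$ of at least $e^{\nu n/3}$ such points whose projections lie in one of these intervals.

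For $y\in Y$, let $\sigma_y:[0,n]\to\lambda$ be the geodesic from $x$ to $y$, and let $k_y$ be its holonomy, with values in $\tau_i$. Consider the vertical segment of radius $e^{-\nu n/4}$ about $x$. Using $D(x,\cdot)\leq2$ and the distortion estimate inductively along $\sigma_y$, we see that this segment keeps length at most $e^{-\nu n/8}$. Moreover $k_y'=\Delta e^{o(n)}$ on it.

Let $I_0$ be the vertical segment of radius $e^{-\nu n/3}$ about $x$. It follows that for all $y,y'\in Y$,
\begin{equation}\label{eq:near}
k_{y'}^{-1}k_y\text{ is defined on }I_0,\text{ has derivative }e^{o(n)},\text{ and moves }x\text{ by at most }e^{-\nu n/2+o(n)}.
\end{equation}

\emph{Step 2: three independent paths.} Fix a lift $\wt\tau_i$ of $\tau_i$, and let $A_y$ be the deck transformation with $A_yy\in\wt\tau_i$. The $A_y$ are distinct, because $\lambda$ meets each lift of $\tau_i$ at most once. Partition $M$ into finitely many small cells, each well inside a box, and lift the cells to $\wt M$. For integers $0\leq p\leq q\leq n$ and lifted cells $V,V'$, put
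\[
Y(p,q,V,V')=\{y\in Y:\sigma_y(p)\in V,\ A_y\sigma_y(q)\in V'\}.
\]
Choose these data to maximize $|Y(p,q,V,V')|\,e^{-\nu(q-p)/6}$. Call the resulting set $Y_0$, and put $m=q-p$.

Comparison with $p=0$, $q=n$ shows that $|Y_0|$ is at least a constant times $e^{\nu n/6}$. On the other hand, $A_yV$ is within distance $O(m+1)$ of $V'$ for every $y\in Y_0$, so $|Y_0|\leq e^{O(m+1)}$. Hence $m\geq\nu'n$ for a constant $\nu'>0$.

By maximality, for any integer $0\leq s\leq m$, the proportion of $y\in Y_0$ for which $\sigma_y(p+s)$ lies in a given cell is at most $e^{-\nu s/6}$. The same holds for $A_y\sigma_y(q-s)$. A ball of fixed radius meets boundedly many cells. So, given $R$, we can fix $s$ independently of $n$ and find $y_1,y_2,y_3\in Y_0$ with the following property. The three points $\sigma_{y_j}(p+s)$ are pairwise more than $R$ apart in $\wt M$, and so are the three points $A_{y_j}\sigma_{y_j}(q-s)$. We take $R$ so large that two points of a leaf that are more than $R-1$ apart in $\wt M$ have leafwise distance much larger than $R_0+1$. Put
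\[
u=k_{y_2}^{-1}k_{y_1},\qquad v=k_{y_3}^{-1}k_{y_1}.
\]

\emph{Step 3: a loop with weak holonomy.} By \eqref{eq:near}, all words of length at most $30$ in $u^{\pm1},v^{\pm1}$ are defined at $x$. Lemma \ref{lem:holder} gives a nontrivial reduced word with a fixed point in $I_0$. Expand it in the maps $k_{y_j}$ and cancel cyclically. We obtain a leafwise loop $c$ in $M$ made of $2l\geq2$ parallel copies of the paths $\sigma_{y_j}$, traversed alternately forward and backward. Cyclically consecutive copies have different indices $j$. By Step 1,
\begin{equation}\label{eq:weak}
|\log D(c)|\leq l\cdot o(n).
\end{equation}

Lift $c$ to a bi-infinite path in a leaf $\mu$ of $\wt\FF$. Consider two consecutive copies that share their initial point. At time $p$ they are both very close to the same translate of $V$. Since $\mu$ meets a lifted box in at most one plaque, they are then within leafwise distance $R_0$. At time $p+s$ their leafwise distance is much larger than $R_0+1$. For two consecutive copies that share their terminal point, the same statements hold at times $q$ and $q-s$.

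Keep only the part of each copy between times $p$ and $q$, and join consecutive parts by arcs of length at most $R_0$. Each part is vertically $e^{-\nu n/8}$-close to a geodesic. So on any fixed scale it is a $(1,1)$-quasi-geodesic once $n$ is large. At each junction, the two adjacent parts have diverged by time $s$, so their Gromov product is at most $s+O(R_0+1)$. The new path is therefore a local quasi-geodesic, with constants independent of $n$, on a scale that tends to infinity with $n$. By the local-to-global principle in the hyperbolic plane, it is a uniform quasi-geodesic.

This path is invariant under the deck transformation represented by $c$. So $c$ is freely homotopic in its leaf to a closed geodesic of length at least a constant times $lm\geq\nu'ln$. For large $n$, Proposition \ref{prop:loops} now contradicts \eqref{eq:weak}.
\end{proof}

\section{Building the flow}\label{sec:flow}

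We can now prove the main implication. We use two known results. A nonsingular expansive flow on a closed 3-manifold has transverse stable and unstable foliations, which are regular except for prong singularities along finitely many closed orbits \cite{IM90,Pat93}. If there are no such orbits, the flow is called \textbf{topologically Anosov}. A transitive topologically Anosov flow on a closed 3-manifold is orbit equivalent to a smooth Anosov flow \cite[Theorem A]{Sha21}.

\begin{proof}[Proof of Theorem \ref{thm:main}, ``only if'']
By Proposition \ref{prop:expand} and compactness, there is $N$ such that every point starts a path of length at most $N$ with $D>2$. Concatenating such paths from any point $x_0$ of a leaf $\lambda$ of $\wt\FF$, we get points $x_i\in\lambda$ with
\[
d(x_i,x_{i+1})\leq N,\qquad D(x_i,x_j)\geq2^{j-i}\quad(i\leq j).
\]
By \eqref{eq:lip} they form a uniform quasi-geodesic. By the Morse lemma and \eqref{eq:lip} again, the geodesic ray $r$ from $x_0$ to their limit satisfies
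\begin{equation}\label{eq:uniform}
D(r(0),r(t))\geq c_0e^{\chi t}\qquad(t\geq0),
\end{equation}
where $c_0,\chi>0$ do not depend on $x_0$ or $\lambda$.

The leafwise unit vectors whose rays satisfy \eqref{eq:uniform} form a compact set. By Proposition \ref{prop:unique}, this set contains exactly one vector at each point of $M$, so it is a continuous section. We obtain a continuous nonsingular flow $\psi$ on $M$. Its orbits in each lifted leaf are the geodesics toward the expanding direction, and the holonomy along them satisfies \eqref{eq:uniform}.

Suppose that the forward orbits of $p$ and $q$ stay very close, up to reparametrization. The vertical segment from $p$ to the local leaf of $q$ then stays short when transported along the orbit of $p$. By \eqref{eq:uniform} and the distortion estimate, it is a point. So $p$ and $q$ lie in the same plaque. Conversely, nearby points of a plaque have forward asymptotic orbits, up to a time shift. If the backward orbits stay close as well, they lift to geodesics at bounded distance in one leaf, and so they coincide. Thus $\psi$ is expansive and its local stable sets are neighborhoods in the plaques of $\FF$. There are no prong singularities, so $\psi$ is topologically Anosov with weak stable foliation $\FF$.

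In a lifted leaf, the union of the orbits through a nonempty open set contains a half-plane. So the closure of a nonempty $\psi$-invariant open subset of $M$ contains arbitrarily large leafwise disks. It therefore contains a leaf, and it equals $M$ by minimality. Hence $\psi$ is transitive, and it is orbit equivalent to a smooth Anosov flow. After a change of time, $\psi$ is conjugate to that flow. By \eqref{eq:uniform}, $\FF$ is an Anosov foliation.
\end{proof}

\section{Stability of Anosov foliations}\label{sec:converse}

It remains to prove the easy direction, for which we adapt the shadowing argument of \cite{Sul85}.

\begin{proof}[Proof of Theorem \ref{thm:main}, ``if'']
Let $\psi$ be the flow in the definition of an Anosov foliation, and give the leaves the metric coming from its smooth model. Fix a small $r>0$ and a large integer $T$ with two properties. First, the holonomy along any orbit segment of duration at least $T$ has derivative at least $4$. Second, if $p,q$ are within distance $2r$ in a lifted leaf, then $\psi_{T+1}(p)$ is within $r/4$ of $\psi_t(q)$ for some $t\in[T,T+2]$. Fix $n$ so large that $t$ can be taken to be a multiple of $1/n$, at the cost of replacing $r/4$ by $r/2$.

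Let $\GG$ be a foliation near $\FF$. Below, $o(1)$ denotes quantities that tend to zero uniformly as $\GG\to\FF$. Push the path $\psi_{[0,1/n]}(p)$ vertically into the leaf of $\GG$ through $p$, and let $f(p)$ be its endpoint. Then $f$ is continuous and is $o(1)$-close to $\psi_{1/n}$.

Fix a small $\epsilon>0$, and consider the continuous maps $H:M\to M$ that move each point vertically by at most $\epsilon$. Let $\Phi H(p)$ be the point on the vertical through $p$ that is sent to $H(f(p))$ by the holonomy of $\FF$ along $\psi_{[0,1/n]}(p)$. The iterate $\Phi^{nT}$ is a $1/2$-contraction of this space of maps, and it moves the identity by $o(1)$. Its unique fixed point $H$ is $o(1)$-close to the identity and is also fixed by $\Phi$. So $H(p)$ and $H(f(p))$ are joined by a path in a leaf of $\FF$ that follows the orbit segment of $p$.

Call a pair $(p,q)$ \emph{close} if $q$ is within vertical distance $\epsilon$ of the disk of radius $r$ about $p$ in its leaf of $\FF$. For such a pair, let $\Delta_\GG$ be the vertical distance from $q$ to the local leaf of $\GG$ through $p$. Let $\Delta_\FF$ be the vertical distance from $H(q)$ to the local leaf of $\FF$ through $H(p)$. Both differ by $o(1)$ from the vertical distance between $q$ and the disk.

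Suppose that one of $\Delta_\GG,\Delta_\FF$ vanishes. Then the other is $o(1)$, and the pair $(f^{n(T+1)}(p),f^m(q))$ is again close for some $m\in[nT,n(T+2)]$. The two new vertical segments are the images of the old ones under the holonomies of $\GG$ and $\FF$ along the orbit segment of $q$. Both holonomies expand by a factor of at least $2$. So the quantity that vanished still vanishes, while the other at least doubles and remains $o(1)$. Repeating this forever, we conclude that $\Delta_\GG=0$ if and only if $\Delta_\FF=0$.

If $H(p)=H(q)$, then $p$ and $q$ lie on a short vertical segment and $\Delta_\FF=0$. Hence $\Delta_\GG=0$ and $p=q$. So $H$ is an injective continuous map of a closed connected manifold to itself, and therefore a homeomorphism. It is $o(1)$-close to the identity and carries $\GG$ to $\FF$.
\end{proof}

\end{document}
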